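# Knapsack in Almost $n\,w_{\max}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Knapsack with $n$ items, largest weight $w_{\max}$ and arbitrary integer profits in deterministic time $n\,w_{\max}^{1+o(1)}$, up to polylogarithmic factors. This answers a question of Jin up to the $o(1)$. If profits are at most $p_{\max}$, we also obtain expected time $n+w_{\max}^{1+o(1)}\sqrt{p_{\max}}$. When the two parameters are equal, this lowers the exponent from $1.961$ to $3/2$. Both results follow from a decomposition theorem for bounded integer programs with a fixed number of equations. The theorem also reduces these programs to $(\min,+)$-convolution with no loss in the exponent.

## 1. Introduction

Mucha, Węgrzycki and Włodarczyk [MWW] sought the true complexity of Knapsack-type problems. They combined pseudopolynomial algorithms with additive structure, and pointed to $(\min,+)$-convolution as the obstacle for Knapsack. Approximation schemes with running time $\tilde O(n+1/\varepsilon)$ for Partition [CLMZ1] and $\tilde O(n+1/\varepsilon^2)$ for Knapsack [CLMZ2, Mao] followed. Subset Sum can now be solved exactly in time $n+w_{\max}^{1+o(1)}$ [JM, CMZ1]. This paper concerns exact Knapsack, where polynomial gaps remained.

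### Results

Let $A\in\mathbb Z^{r\times n}$ have rank $r$ and columns $a_i$. Let $\Delta$ be the largest absolute value of an $r\times r$ minor. For integer data with all $u_i\ge1$, consider

$$\min\{c\cdot z:\ Az=t,\ 0\le z\le u,\ z\in\mathbb Z^n\}.\tag{IP}$$

The number $r$ is fixed. The notation $\tilde O$ hides polynomials in $\log n$ and in the bit length of an input number. The notation $O^*$ also hides a factor

$$\exp\!\big(O((\log\Delta\,\log\log\Delta)^{2/3})\big)=\Delta^{o(1)}.$$

Let $\mu\ge1$ be any exponent such that integer $(\min,+)$-convolution of length $k$ takes time $\tilde O(k^\mu)$. Alman and Vassilevska Williams [AV] showed that one can take $\mu<2$.

**Theorem 1.**

- (a) Problem (IP) can be solved deterministically in time $O^*(n\Delta)$.
- (b) It can be solved in time $\tilde O(n)+O^*(\Delta^\mu)$, by a deterministic reduction to $(\min,+)$-convolution.
- (c) Its feasibility can be decided deterministically in time $\tilde O(n)+O^*(\Delta)$.

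Within the same bounds we obtain the optimal values, or feasibility, for all right-hand sides in the *window* $t+\operatorname{conv}(\pm a_1,\dots,\pm a_n)$.

In Bounded Knapsack there are $n$ item types with positive integer weights, profits and multiplicities. We maximize profit subject to total weight at most $t$. Put $s=\min(w_{\max},p_{\max})$ and $S=\max(w_{\max},p_{\max})$, and read $O^*$ with $\Delta=s$.

**Theorem 2.** Bounded Knapsack, and hence 0-1 Knapsack, can be solved

- (a) deterministically in time $O^*(ns)$;
- (b) in time $\tilde O(n)+O^*(s^\mu)$;
- (c) by a Las Vegas algorithm in expected time $\tilde O(n)+O^*(s\sqrt S)$.

### Previous bounds

The table omits input-reading terms and polylogarithmic factors.

| Setting | Previous bounds | This paper |
|---|---|---|
| Knapsack, few items | $n^{3/2}s$, randomized [HX] | $n\,s^{1+o(1)}$ |
| Knapsack, many items | $s^2$ [Br2, Jin]; $s^{4(3-\mu)/(8-3\mu)+\varepsilon}$ [Zh] | $s^{\mu+o(1)}$ |
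| Small weights and profits | $s^{1.961}$ [Zh]; $t\sqrt{p_{\max}}$ [BDP] | $s^{1+o(1)}\sqrt S$ |
| (IP), entries at most $a$ | $n\Delta^2$ [Gr]; $a^{2r+\varepsilon}$ [CMZ2], with a polynomial saving in [EF] | $\Delta^{o(1)}\min(n\Delta,\Delta^\mu)$, where $\Delta=O(a^r)$ |

Pisinger [Pi] solved Subset Sum in time $O(nw_{\max})$ in 1999. Jin [Jin, §1.4] asked for time $\tilde O(nw_{\max})$ for Knapsack. Theorem 2(a) achieves this with subpolynomial overhead; polylogarithmic overhead remains open. Under SETH the exponent of $w_{\max}$ cannot be lowered [ABHS].

The exponent $3/2$ in Theorem 2(c) was known for *unbounded* Knapsack [BC]. Theorem 1(c) is a by-product: almost-linear feasibility algorithms in terms of the largest entry are due to [JM, CMZ1]. I know [EF] only from excerpts. The text of the recent preprint [FP] was unavailable to me, so I make no comparison with it.

The window version of Theorem 1(b) is tight. Given sequences $f_i,g_j$ with $0\le i,j<k$, take items of weights $10k+i$ and $15k+j$, with costs $f_i$ and $g_j$. The optima at $25k,\dots,27k-2$ form their $(\min,+)$-convolution.

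### Method and credit

We cover the targets by cells adapted to the LP value function. In each cell, an optimum differs from the LP solution in only a few "heavy" items. We recurse on the remaining "light" items. These are either short in some direction, or become so after we append a hidden integer coordinate.

Macbeath-region coverings, reserves of items for rounding, and lifting along thin directions were brought to these problems in [JM, CMZ1]. They were combined with LP prices in [CMZ2]. We use all of these ingredients.

What is new is a decomposition that handles arbitrary costs, has almost-linear size, and is built in almost-linear time before any dynamic programming. Its construction uses dissociated sets and needs no inverse theorem from additive combinatorics. To evaluate it we use color coding, as in [Br1], and a sparse version of the monotone convolution algorithm of [CDXZ].

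## 2. The decomposition theorem and its consequences

Regard variable $i$ as $u_i$ *items*, and let $N=\sum_i u_i$. Items with zero column are decided separately. A *class* consists of all items with a given column and is named by that column.

A *selection* $z$ specifies a count $z_a$ for each class. Its *sum* is $\sum_a z_a a$, and its cost is that of the cheapest $z_a$ items of each class. After sorting in time $\tilde O(n)$, the cost within one class can be evaluated in time $\tilde O(1)$.

Logarithms are binary. Let $L=\max(L_0,\lceil\log\Delta\rceil)$, where $L_0$ is a sufficiently large constant depending on $r$. Let the integer $\beta\ge L$ bound $\log N$ and all input bit lengths, with $\beta=\tilde O(1)$. Put

$$Q=\beta^{10}\,2^{\lceil (L\log L)^{2/3}\rceil},\qquad R=Q^8,\qquad D=r+\big\lceil L^{1/3}(\log L)^{-2/3}\big\rceil,\qquad m=2L.$$

Thus $O^*$ hides $Q^{O(1)}$. We have $\Delta Q^r\le Q^D$ and $2^{O(D^2\log^2L)}=Q^{O(1)}$. By the choice of $L_0$, every quantity of order $2^{O(\log^2L)}$ that occurs below is at most $Q$.

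A *progression* of dimension $d$ is a set $X=\{\sum_{j\le d}k_jv_j:k_j\in\mathbb Z,\ |k_j|\le N_j\}$, given with this description. Its volume is $\operatorname{vol}X=\prod_j(2N_j+1)$.

**Theorem 3 (decomposition).** In deterministic time $\tilde O(n)+O^*(\Delta)$ one can construct a rooted forest with at most $D$ nodes on each downward path. Each node $\nu$ carries disjoint sets of classes $H_\nu,I_\nu$, a selection $b_\nu$ from $H_\nu$, a point $o_\nu\in\mathbb Z^r$, and a progression $X_\nu\subseteq\mathbb Z^r$ of dimension at most $D$. They satisfy the following.

1. The set $H_\nu\cup I_\nu$ consists of all classes if $\nu$ is a root, and equals $I_{\mathrm{parent}(\nu)}$ otherwise.
2. We have $|H_\nu|\le\operatorname{vol}X_\nu$ and $\sum_\nu\operatorname{vol}X_\nu=O^*(\Delta)$.
3. Every feasible right-hand side in the window has an optimal selection $z$ and a path from a root to a node with $I_\nu=\emptyset$, such that at every node $\nu$ of the path:
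   - the difference $\delta=z|_{H_\nu}-b_\nu$ satisfies $\|\delta\|_1\le Q^9$, and $\delta_aa\in X_\nu$ for all $a\in H_\nu$;
   - every *hybrid* has its sum in $o_\nu+X_\nu$. A hybrid is a selection from $H_\nu\cup I_\nu$ that agrees with $b_\nu$ on some subset of $H_\nu$ and with $z$ elsewhere.

### Proof of Theorem 1

We evaluate the forest bottom-up. A *table* stores (sum, cost) pairs of actual selections, keeping the cheapest for each sum.

At node $\nu$, start with the union of the children's tables, or with $\{(0,0)\}$ if $I_\nu=\emptyset$. Add $b_\nu$ to every entry. Then allow changes in the classes of $H_\nu$ as described below, always discarding sums outside $o_\nu+X_\nu$.

Along the path of Theorem 3, consider the hybrid that agrees with $b_\nu$ on the unprocessed classes. By induction, the table contains an entry with the sum of this hybrid and no greater cost. So the root tables contain all the optimal values. A solution is recovered by backtracking.

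**(a)** Process the classes one at a time, trying every admissible change of absolute value at most $Q^9$. This takes time $O^*(n\operatorname{vol}X_\nu)$.

**(b)** Number the classes of $H_\nu$ and color them by their residues modulo a prime. The support of $\delta$ has at most $Q^9$ elements. The product of their pairwise differences has $Q^{O(1)}$ prime factors, so one of the first $Q^{O(1)}$ primes gives them distinct colors. Try all these primes and unite the results.

For each color, form the table of all changes $(\delta_aa,\text{ change in cost})$ to a single class of that color, with $|\delta_a|\le Q^9$ and $\delta_aa\in X_\nu$. Include $(0,0)$. Convolve these tables into the current table, one color at a time.

Representing points of $X_\nu$ by coefficient vectors turns each step into a $(\min,+)$-convolution of length at most $2^D\operatorname{vol}X_\nu$. The total time is $O^*(\sum_\nu(\operatorname{vol}X_\nu)^\mu)=O^*(\Delta^\mu)$.

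**(c)** Proceed as in (b), with zero costs and the FFT. ∎

### Proof of Theorem 2

One pair *dominates* another if it is different and no larger in either coordinate. The *front* of a set consists of its undominated pairs.

**Lemma 4.** Let $X\subseteq\mathbb Z$ be a progression of dimension at most $D$. Given two tables contained in $X\times\{0,\dots,S'\}$, with $S'\ge1$, the front of their sumset can be computed in expected time $O^*(\sqrt{S'}\operatorname{vol}X)$.

*Proof.* For $x\in X+X$, define

$$C_l(x)=\min\{\lfloor c_1/2^l\rfloor+\lfloor c_2/2^l\rfloor:\ x_1+x_2\le x\},$$

where $(x_1,c_1)$ and $(x_2,c_2)$ range over the two tables. The function $C_0$ determines the front, and $C_l$ is trivial when $2^l>S'$. We compute $C_l$ from $C_{l+1}$.

Replace each cost $c_i$ by $\lfloor c_i/2^l\rfloor$, and then each table by its front. This preserves $C_l$, and costs now decrease strictly with the first coordinate. Finite values satisfy $C_l(x)\in2C_{l+1}(x)+\{0,1,2\}$. A pair attaining $C_l(x)$ also attains $C_l(x_1+x_2)$. It therefore suffices to answer three queries for each $x$ and then take prefix minima. A query asks whether a given $(x,v)$ lies in the sumset.

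Let $q_0$ be a power of two in $[2\sqrt{S'},4\sqrt{S'}]$, and choose a random prime $q\in[q_0,2q_0]$. One FFT of size $O(2^Dq\operatorname{vol}X)$ counts, for all queries, the pairs with $x_1+x_2=x$ and $c_1+c_2\equiv v\pmod q$. We must subtract the *false* pairs, those with $c_1+c_2\ne v$.

For $0\le i\le\log q_0$, split each front into blocks according to dyadic cost intervals of length $2^i$. The blocks of one front occupy disjoint intervals in the first coordinate. Hence only $O(1+S'/2^i)$ pairs of blocks have $x$ in the sum of their first-coordinate intervals.

Call such a pair *suspicious* if the sum of its cost intervals contains some $v'\ne v$ with $q\mid v'-v$. Each difference $v'-v$ has $O(1)$ prime factors that are at least $q_0$. So a pair is suspicious with probability $O(2^i\log q_0/q_0)$, and each level has $O(\sqrt{S'}\log q_0)$ suspicious pairs in expectation.

At the top level we find them by merging two lists of $O(\sqrt{S'})$ intervals. At each lower level, a suspicious pair is one of at most four subpairs of a suspicious pair one level up. At level zero the blocks are single points, and the suspicious pairs are exactly the false pairs. ∎

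Now assume that the items do not all fit. Give each item the pair $(w_i,-p_i)$. Use a coordinate bounded by $s$ as its column and the other as its cost.

Consider a feasible solution of maximum profit and, subject to that, minimum weight. Its weight lies in $(t-w_{\max},t]$, and its profit is within $p_{\max}$ of the greedy value. Thus its column sum $t^*$ lies in a known window, and its cost lies in a known interval of length $S$. Parts (a) and (b) follow from Theorem 1.

For (c), take the selection $z$ and the path that Theorem 3 provides for $t^*$. The pair of $z$ is undominated. Hence the restriction of $z$ to any set of classes is undominated among selections from those classes. In the algorithm of Theorem 1(b), we can therefore replace every table by its front without losing the entries that lead to $z$.

At a node on the path, every hybrid has cost within $DQ^9S$ of

$$\operatorname{cost}(z)-\sum_{\nu'\text{ a proper ancestor}}\operatorname{cost}(b_{\nu'}).$$

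So at each node we may discard all costs outside a known interval of length $O^*(S)$. The color tables also have cost range $O^*(S)$. After translating the tables, Lemma 4 performs each convolution. The total expected time is $O^*(\sqrt S\sum_\nu\operatorname{vol}X_\nu)=O^*(s\sqrt S)$. ∎

The rest of the paper proves Theorem 3.

## 3. Tools

A *body* is a compact, convex, origin-symmetric set with nonempty interior. We write $\|\cdot\|_C$ for the norm with unit ball $C$. For a full-rank lattice $\Lambda\subset\mathbb R^d$, we write $|C|_\Lambda=|C\cap\Lambda|$.

**(T1)** For a body $C$, any $v$, and $k\ge1$, we have $|v+kC|_\Lambda\le(4k+1)^d|C|_\Lambda$.

Indeed, a volume argument covers $v+kC$ by $(4k+1)^d$ translates of $C/2$. Differences of points in one translate lie in $C$.

**(T2)** For an origin-symmetric parallelepiped $P$, one can compute in polynomial time a $d$-dimensional progression $X$ with $P\cap\Lambda\subseteq X\subseteq\Lambda$ and $\operatorname{vol}X\le2^{O(d^2)}|P|_\Lambda$.

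To see this, map $P$ to $[-1,1]^d$ and take an LLL-reduced basis $v_1,\dots,v_d$. Each $v_j$ has distance at least $2^{-O(d)}\|v_j\|_2$ from the span of the others [Ba]. So points of $P$ have $j$th coefficient at most $2^{O(d)}/\|v_j\|_2$ in absolute value. Conversely, all combinations with coefficients bounded by $1/(d\|v_j\|_2)$ lie in $P$.

**(T3)** With $O(d^2\log(2d))$ linear optimizations over a body $C$, one can find an origin-symmetric parallelepiped $P$ with $C\subseteq P\subseteq2dC$. This is the barycentric spanner algorithm of [AK].

**(T4)** A compact convex set in $\mathbb R^k$ that avoids a full-rank lattice has width $O(k^2)$ under some nonzero linear functional that is integral on the lattice [KL].

**(T5)** In a lattice of rank $k\ge2$, a nonzero vector within a factor $2^{O(\log^2k)}$ of the shortest can be found deterministically in time $2^k$ times a polynomial. Use Schnorr's algorithm [Sc], which for block size $b$ achieves factor $b^{O(k/b)}$ in time $b^{O(b)}$ times a polynomial. Take $b$ to be a small multiple of $k/\log k$.

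For a finite set $\mathcal A$ of lattice vectors, let $\operatorname{ind}\mathcal A$ be the largest index $[\mathbb Z\mathcal A:\mathbb ZB]$ over bases $B\subseteq\mathcal A$ of its span. For the input columns, $\operatorname{ind}\mathcal A\le\Delta$.

**(T6)** If $\mathcal A'\subseteq\mathcal A$, then $\operatorname{ind}\mathcal A'\le\operatorname{ind}\mathcal A$.

Indeed, extend a basis $B'\subseteq\mathcal A'$ to a basis $B\subseteq\mathcal A$. Then $\mathbb Z\mathcal A'/\mathbb ZB'$ embeds in $\mathbb Z\mathcal A/\mathbb ZB$.

## 4. Instances

An *instance* of the recursion consists of:

- some of the original classes, each with a current column;
- the lattice $\Lambda$, of rank $d$, generated by the current columns;
- a homomorphism $\psi:\Lambda\to\mathbb Z^r$ taking each current column to its original column;
- a finite set $T\subset\Lambda$ of targets.

From now on $a_e$ is the current column of item $e$, and $Ay=\sum_e y_ea_e$. A subscript restricts a sum to a set of items, as in $A_Gy$. Let $\iota$ be the value of $\operatorname{ind}$ on the current columns. We will maintain $\iota\le\Delta$ and $d\le D$.

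Choose a basis among the columns. While some column has a coefficient of absolute value greater than 2, swap it into the basis. Each swap at least doubles the index, so there are at most $L$ swaps. In the resulting coordinates the unit vectors are columns, $[\Lambda:\mathbb Z^d]\le\Delta$, and all columns lie in

$$K=[-2,2]^d.$$

The **size** of the instance is $|T+RK|_\Lambda$. Its **potential** is $\iota Q^d$.

A set of items is *dissociated* if its subsets have distinct column sums. A dissociated set of $k$ items satisfies $2^k\le|kK|_\Lambda\le\Delta(4k+1)^D$. This fails for $k=m$, so dissociated sets have fewer than $m$ items. If $B$ is a maximal dissociated subset of $G$, then every column of $G$ is a $\{0,\pm1\}$-combination of the columns of $B$.

We now make two temporary changes to the instance. Neither is passed on to its children.

**Dummy items.** Discard the targets outside $NK$, which are infeasible. For each unit vector and its negative, add $2(N+Q^6)$ dummy items with that column. Give each a cost exceeding the sum of the absolute costs of all original items by one. Every point of $T+Q^6K$ is now fractionally feasible, and no optimum for an originally feasible target uses a dummy. The value $\iota$ is unchanged. Let $E$ be the enlarged item set.

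**Perturbation.** Number the items $e=1,\dots,|E|$ class by class, by nondecreasing cost within each class. Put

$$\Omega=(d+2)\Delta|E|^{d+1},\qquad \hat c_e=\Omega^{d+1}c_e+\sum_{j=0}^d(\Omega e)^j.$$

The added terms total less than $\Omega^{d+1}$. So a $\hat c$-optimal 0/1 solution is $c$-optimal.

For any $d+1$ distinct items and integers $|\gamma_e|\le\Delta$, not all zero, we have

$$\textstyle\sum_e\gamma_e\hat c_e\ne0.\tag{1}$$

Indeed, by the Vandermonde determinant there is a least $j\le d$ with $\sum_e\gamma_ee^j\ne0$. This sum has absolute value less than $\Omega$, so the left side of (1) is not divisible by $\Omega^{j+1}$.

## 5. The structure around one target

Define the convex function $F(v)=\min\{\hat c\cdot y:Ay=v,\ y\in[0,1]^E\}$, with value $+\infty$ where the program is infeasible. Fix a target $x\in T$, called the *center*. Let $y^*$ and $\lambda$ be optimal primal and dual solutions at $x$.

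Put $b_e=1$ if $\hat c_e<\lambda\cdot a_e$, and $b_e=0$ otherwise. Put $\rho_e=|\hat c_e-\lambda\cdot a_e|$. By LP duality, every $y\in[0,1]^E$ satisfies

$$g(y):=\sum_e\rho_e|y_e-b_e|=\hat c\cdot y-F(x)-\lambda\cdot(Ay-x).$$

So $g$ is affine on the cube, and it ranks solutions with a given sum exactly as $\hat c$ does. We write $g_G$ for the sum over $e\in G$. A 0/1 vector $z$ *deviates* at $e$ if $z_e\ne b_e$.

By Cramer's rule, the columns of any $d+1$ items have an integer dependency with coefficients bounded by $\Delta$. Together with (1), this gives:

$$\text{at most $d$ items have }\rho_e<\frac1{(d+1)\Delta}.\tag{2}$$

Since $g(y^*)=0$, it follows that $Ab\in x+dK$.

### 5.1 Affordable changes

For $\tau>0$, define

$$U_\tau=\Big\{\tfrac{y-y'}2:\ y,y'\in[0,1]^E,\ A(y+y')=2x,\ g(y)+g(y')\le2\tau\Big\},$$

$$M_\tau=AU_\tau=\{v:\ F(x+v)+F(x-v)\le2F(x)+2\tau\}.$$

**Lemma 5.** Let $k\ge1$.

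1. The set $U_\tau$ is convex and *solid*: if $u\in U_\tau$ and $|u'_e|\le|u_e|$ for all $e$, then $u'\in U_\tau$.
2. We have $U_\tau\subseteq U_{k\tau}\subseteq kU_\tau$. Every $u\in U_\tau$ satisfies $\sum_e\rho_e|u_e|\le\tau$.
3. Suppose $dK\subseteq M_\tau$. If $y\in[0,1]^E$ satisfies $Ay\in x+M_\tau$ and $g(y)\le k\tau$, then $y-b\in8kU_\tau$.

*Proof.* Convexity is clear. Swapping $y_e$ with $y'_e$ changes the sign of one coordinate, and a convex set invariant under sign changes is solid. For part 2, shrink $y$ and $y'$ towards $y^*$ by the factor $k$. The last assertion of part 2 is the triangle inequality.

For part 3, by part 2 it suffices to treat $k=1$. There is $y'$ with $A(y+y')=2x$ and $g(y')\le2\tau$. Put $p=(y+y')/2$. Then $y-p\in U_{2\tau}\subseteq2U_\tau$ and $(p-y^*)/2\in U_\tau$. Hence $y-y^*\in4U_\tau$. The same argument gives $b-y^*\in4U_\tau$. ∎

We call $\tau$ a *height*. It is **fat** if $Q^6K\subseteq M_\tau$, and **thin** otherwise. The *cheap* items at height $\tau$ are

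$$E_\tau=\{e:\rho_e\le\tau/Q^4\}.$$

**Lemma 6.** Let $\tau$ be fat, and let $G\subseteq E_\tau$ omit at most $Q^4$ cheap items. Then

$$\tfrac12M_\tau\subseteq\mathcal S_G:=\{A_G(y-b):\ y\in[0,1]^G,\ g_G(y)\le2\tau\}.$$

In particular, the columns of $G$ span $\mathbb R^d$.

*Proof.* Let $y\in[0,1]^E$ have $g(y)\le2\tau$. Then $\sum_{e\notin G}|y_e-b_e|\le3Q^4$, so

$$A_G(y-b)\in(Ay-x)+(3Q^4+d)K.\tag{3}$$

Every point of $M_\tau$ equals $Ay-x$ for such a $y$. By (3) and fatness, $M_\tau\subseteq\mathcal S_G+\frac12M_\tau$. Comparing the support functions of these compact convex sets proves the lemma. ∎

### 5.2 Hidden coordinates

**Lemma 7.** At a fat height one can find sets $V\subseteq G\subseteq E_\tau$, a dissociated set $B$, and a vector $\varphi(a)\in\{0,\pm1\}^B$ for each column $a$ of $V$, with the following properties. Write $\pi(k)=\sum_{e\in B}k_ea_e$, and let $\Gamma$ be the lattice generated by the vectors $\varphi(a)$.

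1. We have $|E_\tau\setminus V|\le Q^4/2$ and $\pi(\varphi(a))=a$.
2. The columns of $G$ generate the lattice $\pi\Gamma$.
3. The set $V$ contains $Q^3$ disjoint sets of items, each of which $\varphi$ maps to a basis of $\operatorname{span}\Gamma$.
4. There is a vector $\sigma$ such that, for every $k\in\mathbb Z^B$ with $\|k\|_\infty\le m$, the vector $\sigma+\pi(k)$ is a subset sum of $G\setminus V$.

*Proof.* Start with $G=E_\tau$ and repeat the following round.

- Put $V=G$. Remove $2m^2$ *blocks* from $V$ in succession, each a maximal dissociated subset of what remains.
- Let $B$ be a maximal dissociated subset of the remaining set $V$, without removing it. For each column $a$ of $V$, choose $\varphi(a)\in\{0,\pm1\}^B$ with $\pi(\varphi(a))=a$.
- Greedily look for $Q^3$ disjoint subsets of $V$ that map to bases of $\operatorname{span}\varphi(V)$. On failure, delete the bases found and try again. Each failure lowers the dimension of this span.
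- Stop if the columns of $V$ and of $G$ generate the same lattice. Otherwise put $G=V$.

A round removes at most $2m^3+m^2Q^3$ items, so $L+1$ rounds remove at most $Q^4/2$. By Lemma 6, the remaining columns span $\mathbb R^d$ throughout these rounds. Their lattice therefore has index at most $\Delta$ in $\Lambda$. This index at least doubles in each unsuccessful round, so one of the first $L+1$ rounds succeeds. This proves properties 1–3.

For property 4, assign $2m$ blocks of the last round to each $e\in B$. By maximality, each of these blocks has two subsets whose sums differ by $a_e$. Call them its off and on states. Let $\sigma$ be the total when exactly $m$ blocks are on for each $e$. Turning on $m+k_e$ blocks instead gives $\sigma+\pi(k)$. ∎

Write $\varphi(u)=\sum_{e\in V}u_e\varphi(a_e)$ for a vector $u$ indexed by items, and put

$$\Gamma_0=\Gamma\cap\ker\pi,\qquad W=\varphi(U_\tau)\cap\ker\pi.$$

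By Lemma 5(3), applied to $b$ with one item of $V$ flipped, $\varphi(U_\tau)$ contains every $\varphi(a)/8$. So it is a body in $\operatorname{span}\Gamma$, and $W$ is a body in $\operatorname{span}\Gamma_0$. For $h$ in the dual lattice $\Gamma_0^*$, put $\|h\|=\max_Wh$.

If $\Gamma_0\ne0$, then (T3) approximates this norm by a Euclidean norm within a factor $m^{O(1)}$. Then (T5) finds a nonzero $h\in\Gamma_0^*$ within a factor $\alpha=2^{O(\log^2L)}$ of the shortest. Put

$$Y=\alpha m^3,\qquad Z=130(D+Y).$$

Both are $2^{O(\log^2L)}$.

Call a fat height **flat** if $\Gamma_0\ne0$ and the vector found has $\|h\|\le Y$. Otherwise call it **wide**. At a wide height, every nonzero $h\in\Gamma_0^*$ has $\|h\|>m^3$.

### 5.3 Proximity

**Lemma 8 (exchange).** Let $\tau$ be wide. Let $z\in\{0,1\}^E$ be $\hat c$-optimal for its sum, with $Az\in x+M_\tau/8$. If $z$ has at most $Q^5$ deviations outside $E_\tau$, then $g_{E_\tau}(z)\le4\tau$.

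*Proof.* We construct a cheap replacement for $z$ on $G$. Put $t'=A_Gz-\sigma$, which lies in $\pi\Gamma$ by Lemma 7. We have

$$t'-A_Vb=(Az-Ab)-A_{E\setminus G}(z-b)+A_{G\setminus V}b-\sigma.$$

The right side lies in $M_\tau/8+(d+Q^5+3Q^4)K\subseteq M_\tau/6$. Define

$$\Pi=\{\varphi(y):\ y\in[0,1]^V,\ A_Vy=t',\ g_V(y)\le2\tau\}.$$

We claim that $W\subseteq\Pi-\Pi$, so in particular $\Pi$ is nonempty. By solidity, any point of $W$ is $\varphi(u)$ for some $u\in U_\tau$ supported on $V$, with $Au=0$. Write $u=(y-y')/2$ as in the definition of $U_\tau$. Then $Ay=Ay'=x$ and $A_Vy=A_Vy'$. By (3), $A_V(y-b)\in M_\tau/6$. Therefore

$$2(t'-A_Vb)-A_V(y-b)\in M_\tau/2.$$

Lemma 6 gives $y^\circ\in[0,1]^V$ with $A_Vy^\circ=2t'-A_Vy$ and $g_V(y^\circ)\le2\tau$. The vectors $(y|_V+y^\circ)/2$ and $(y'|_V+y^\circ)/2$ yield two points of $\Pi$ with difference $\varphi(u)$. This proves the claim.

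The set $\Pi$ lies in a translate of $\operatorname{span}\Gamma_0$ by a point of $\Gamma$. Its width under every nonzero $h\in\Gamma_0^*$ exceeds $m^3$. By (T4) it contains a point $\gamma\in\Gamma$. If $\Gamma_0=0$, this is immediate from $\Pi\neq\emptyset$.

Minimize $g_V$ over $\{y\in[0,1]^V:\varphi(y)=\gamma\}$, and take an optimal vertex $y$. It has at most $m$ fractional coordinates. Thus $k=\gamma-\varphi(\lfloor y\rfloor)$ is integral and $\|k\|_\infty\le m$.

Complete $\lfloor y\rfloor$ by a subset of $G\setminus V$ with sum $\sigma+\pi(k)$. The resulting $\tilde z\in\{0,1\}^G$ satisfies

$$A_G\tilde z=A_Gz,\qquad g_G(\tilde z)\le2\tau+(m+Q^4/2)\,\tau/Q^4\le3\tau.$$

Optimality of $z$ gives $g_G(z)\le3\tau$. The items of $E_\tau\setminus G$ contribute at most $\tau$ more. ∎

Now consider the heights $\tau_j=2^{-j}\tau_0$, where $\tau_0=Q^4(|E|+1)\|\hat c\|_1$.

The vector $\lambda$ is a subgradient of $F$ at $x$, and the points $x\pm a_e$ are fractionally feasible. Hence $|\lambda\cdot a_e|\le\|\hat c\|_1$, and so $\sum_e\rho_e\le\tau_0/Q^4$. At height $\tau_0$, therefore, all items are cheap and $g\le\tau_0$ on the whole cube. The dummy items make $\tau_0$ fat.

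If $\tau\le1/((d+1)\Delta)$, then (2) and Lemma 5(2) give $M_\tau\subseteq(d+1)K$, so $\tau$ is thin. The costs $\hat c_e$ have $O(D^2\beta)$ bits. A thin height is thus reached within the first $\beta^3$ heights.

Let $\tau(x)$ be the **first height that is thin or flat**. For the rest of this section, put $\tau=\tau(x)$ and $M=M_\tau$. One of $\tau$ and $2\tau$ is fat, so

$$\tfrac12Q^6K\subseteq M.\tag{4}$$

**Lemma 9 (proximity).** Let $z\in\{0,1\}^E$ be $\hat c$-optimal for its sum, with $Az\in x+M/8$. Then $z$ has at most $Q^5$ deviations outside $E_\tau$. The vector $u$ that equals $z-b$ on $E_\tau$ and zero elsewhere lies in $64U_\tau$.

*Proof.* We show by induction, down to the height $\tau$, that $z$ has at most $8Q^4j$ deviations outside $E_{\tau_j}$ and that $g_{E_{\tau_j}}(z)\le8\tau_j$. Both statements hold for $j=0$, and $8Q^4j\le Q^5$ throughout.

If $\tau_j>\tau$, then $\tau_j$ is wide. Lemma 8 gives $g_{E_{\tau_j}}(z)\le4\tau_j=8\tau_{j+1}$. Each item of $E_{\tau_j}\setminus E_{\tau_{j+1}}$ has $\rho_e>\tau_j/(2Q^4)$, so at most $8Q^4$ of these items deviate. This completes the induction.

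Finally, $A(b+u)\in Az+Q^5K\subseteq x+M$ and $g(b+u)\le8\tau$. Apply Lemma 5(3). ∎

### 5.4 The child instance

Suppose first that $\tau$ is flat, with vector $h$. Since $\Gamma/\Gamma_0$ is free, $h$ extends to an integer-valued functional on $\Gamma$, which we also call $h$. By Hahn–Banach, its restriction to $\operatorname{span}\Gamma_0$ also has a real extension bounded by $Y$ on $\varphi(U_\tau)$. The difference between the two extensions has the form $\ell\circ\pi$ for a linear functional $\ell$ on $\mathbb R^d$.

For each column $a$ of $V$, put

$$\xi(a)=h(\varphi(a))\in\mathbb Z,\qquad\chi(a)=\xi(a)-\ell(a).$$

By solidity,

$$\sum_{e\in V}|u_e|\,|\chi(a_e)|\le Y\qquad\text{for all }u\in U_\tau.\tag{5}$$

If $\tau$ is thin, put $\xi=\chi=\ell=0$.

Let $C=M\cap RK$. By (T3), choose a parallelepiped $P$ with $C\subseteq P\subseteq2dC$. A column $a$ is **light** if

- $Ra\in P$; and
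- in the flat case, $a$ is a column of $V$ and $|\chi(a)|\le1/R$.

All other columns are **heavy**. Define

$$P^+=\{(v,y)\in\mathbb R^d\times\mathbb R:\ v\in P,\ |y-\ell(v)|\le1\},\qquad o^+=\sum_{e\in E\text{ light}}b_e\,(a_e,\xi(a_e)).$$

The **child** of $x$ consists of the light non-dummy items, with their original costs and with columns $(a,\xi(a))$. Its targets are the points of its lattice in $o^++(Z+1)P^+$. Its homomorphism drops the last coordinate and then applies $\psi$.

**Lemma 10.** Let $z$ be $\hat c$-optimal for an originally feasible target in $x+C/8$. Then $z$ has at most $ZR\le Q^9$ heavy deviations, and

$$\sum_{e\text{ heavy}}|z_e-b_e|\,\|a_e\|_P\le Z.\tag{6}$$

Moreover, the sum of the light part of $z$, taken with the child's columns, is a target of the child.

*Proof.* Let $u\in64U_\tau$ be as in Lemma 9. Auerbach's lemma gives functionals $\ell_1,\dots,\ell_d$, bounded by 1 on $M$, with $\|v\|_M\le\sum_j|\ell_j(v)|$ for all $v$. Solidity gives $\sum_e|u_e||\ell_j(a_e)|\le64$ for each $j$. Hence $\sum_e|u_e|\|a_e\|_M\le64d$.

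If $Ra\notin P$, then $\|a\|_M>1/R$. So at most $64dR$ cheap deviations are of this kind. In the flat case there are also at most $Q^4$ cheap deviations outside $V$. By (5), at most $64YR$ deviations in $V$ have $|\chi|>1/R$. Including the $Q^5$ deviations outside $E_\tau$, there are at most $65(d+Y)R$ heavy deviations.

For every column, $\|a\|_P\le\|a\|_C\le\|a\|_M+1/R$. By (4), the deviations outside $E_\tau$ have total $M$-norm at most 1. The left side of (6) is therefore at most $64d+1+65(d+Y)\le Z$.

Since $A(z-b)\in C/8+dK\subseteq P$, the signed sum of the light deviations lies in $(Z+1)P$. By (5), their total $|\chi|$ is at most $64Y+(Q^5+Q^4)/R\le Z$. As $z$ uses no dummy, its lifted light sum lies in the child's lattice and in $o^++(Z+1)P^+$. ∎

**Lemma 11 (progress).** The child has $\iota'\le\iota$, and its potential is at most $\iota Q^{d-1}$.

*Proof.* **Thin case.** There is a functional $\ell_0$ with $\max_K\ell_0=1$ and $\max_M\ell_0<Q^6$. Light columns lie in $(2d/R)M$, so they satisfy $|\ell_0(a)|\le2d/Q^2$. Some unit vector $v$, which is a column, has $|\ell_0(v)|\ge1/(2d)$.

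If the child has rank less than $d$, use (T6). Otherwise take any $d$ independent light columns, and let $j$ be the index in $\Lambda$ of the lattice they generate. By Cramer's rule, the coefficients of $v$ in this basis are bounded by $\iota/j$. Thus

$$\frac1{2d}\le d\cdot\frac{\iota}{j}\cdot\frac{2d}{Q^2}.$$

Hence $j\le4d^3\iota/Q^2\le\iota/Q$, and so $\iota'\le\iota/Q$.

**Flat case.** Flip any $Q^3$ items of $V$ in $b$. Lemma 5(3) applies with $k=1$, so by (5) these items have total $|\chi|$ at most $8Y$. Thus fewer than $Q^3$ items of $V$ have $|\chi|>\eta:=8Y/Q^3$. One of the disjoint bases in Lemma 7(3) avoids all of them.

The map $(\pi,h):\operatorname{span}\Gamma\to\mathbb R^{d+1}$ is onto, because $\pi$ is onto and $h$ is nonzero on its kernel. Therefore

$$\mathcal A=\{(a,\xi(a)):\ a\text{ a column of }V,\ |\chi(a)|\le\eta\}\subset\Lambda\times\mathbb Z$$

has rank $d+1$. In a determinant formed from $\mathcal A$, a row operation replaces the last row $\xi$ by $\chi$. Expanding along that row gives

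$$\operatorname{ind}\mathcal A\le(d+1)\eta\iota\le\iota/Q^2.$$

The child's columns belong to $\mathcal A$, since $1/R\le\eta$. By (T6), $\iota'\le\iota/Q^2$, while the rank grows by at most one. ∎

## 6. Choosing the centers

The next lemma is a form of the standard engulfing property of Macbeath regions [ELR].

**Lemma 12.** Let $x,x'$ be centers with $\tau(x')\le\tau(x)$ and with parallelepipeds $P,P'$. Let $0<\theta\le1/(4d)$. If $x+\theta P$ meets $x'+\theta P'$, then $x'+\theta P'\subseteq x+33d\theta P$.

*Proof.* Write $\tau=\tau(x)$, and use primes for the bodies of $x'$. A common point $p$ lies in both $x+M/2$ and $x'+M'/2$.

Subtract an affine function from $F$ so that $F\ge0$ and $F(x)=0$. This changes neither $M$ nor $M'$. Now $F\le2\tau$ on $x+M$, so $F(p)\le\tau$ and $F(2x-p)\le\tau$. Similarly, on $x'+M'$ the function $F$ exceeds some affine function by between $0$ and $2\tau$. Hence, for $v\in M'$,

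$$F(p+v/2)+F(p-v/2)\le2F(p)+4\tau\le6\tau.$$

The point $x\pm v/4$ is the midpoint of $p\pm v/2$ and $2x-p$. Therefore $F(x+v/4)+F(x-v/4)\le4\tau$, and $v/4\in M_{2\tau}\subseteq2M$.

It follows that $C'\subseteq8C$ and $P'\subseteq16dP$. Finally, $x'+\theta P'\subseteq p+2\theta P'\subseteq x+33d\theta P$. ∎

Put $\theta=1/(528d^2)$, and call $x+\theta P$ the *cell* of $x$. We choose centers in two passes.

1. While some target is unmarked, make it a *candidate*, compute its cell, and mark all targets in that cell.
2. Scan the candidates by decreasing height. *Keep* a candidate if its cell shares no lattice point with a previously kept cell.

By Lemma 12, every target lies in $x+33d\theta P\subseteq x+C/8$ for some kept center $x$. All cells lie in $T+RK$, so

$$\sum_{x\text{ kept}}|\theta P_x|_\Lambda\le\text{size}.\tag{7}$$

Put $\theta'=\theta/(33d)$. For candidates of equal height, the sets $x+\theta'P_x$ are disjoint. Otherwise Lemma 12 would show that the later candidate was already marked. Consequently,

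$$\sum_{x\text{ candidate}}|\theta'P_x|_\Lambda\le\beta^3\cdot\text{size}.\tag{8}$$

## 7. Proof of Theorem 3

Start with the input columns and $T=\Lambda\cap(t+K)$. This set contains every feasible right-hand side in the window. The instance has size $O(R^r\Delta)$ and potential at most $Q^D$.

For every kept center $x$, create a node $\nu$ as follows.

- The sets $H_\nu$ and $I_\nu$ are the heavy and light classes, with dummies omitted.
- The selection $b_\nu$ counts the heavy non-dummy items chosen by $b$.
- The offset is $o_\nu=\psi(x)$.
- The progression $X_\nu$ is the image under $\psi$ of the progression that (T2) gives for $(Z+1)P$.

If $I_\nu\ne\emptyset$, recurse on the child instance. Its nodes become the children of $\nu$.

Property 1 holds by construction. A nonempty instance has potential at least $Q^d\ge Q$. So Lemma 11 gives $\iota\le\Delta$ and $d\le D$ throughout, with at most $D$ nodes on a path.

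### Total volume

The child's columns lie in $P^+/R$. Its own cube $K'$ therefore satisfies $RK'\subseteq2(d+1)P^+$, and so $T'+RK'\subseteq o^++2ZP^+$. By (T1), the child has size at most

$$(4Z+1)(8Z/\theta+1)^d\,|\theta P|_\Lambda=Z^{O(D)}|\theta P|_\Lambda.$$

By (7), the total size grows by a factor of at most $Z^{O(D)}$ per level. All instances together have size at most $Z^{O(D^2)}R^r\Delta=O^*(\Delta)$.

By (T1) and (T2), $\operatorname{vol}X_\nu=O^*(|\theta P|_\Lambda)$. Also $|H_\nu|\le|K|_\Lambda\le\operatorname{vol}X_\nu$. With (7), this proves property 2.

### Optimal solutions

We prove property 3 for every feasible target of every instance, by induction on the potential. Choose a kept center $x$ with the target in $x+C/8$, and let $z$ be $\hat c$-optimal for the target. It uses no dummy and is $c$-optimal.

By Lemma 10, the light part of $z$ reaches a target of the child. It is optimal for that target, since otherwise $z$ could be improved. If the child is nonempty, replace the light part by the optimal selection given by induction. This preserves the sum and the cost, and supplies the rest of the path.

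At $\nu$, Lemma 10 gives $\|\delta\|_1\le Q^9$ and $\sum_a|\delta_a|\|a\|_P\le Z$. Thus each $\delta_aa$ lies in $ZP$. The sum of every hybrid differs from the target by a vector in $ZP$, so it lies in $x+(Z+1)P$. Applying $\psi$ proves property 3.

### Construction time

An instance has at most $|K|_\Lambda$ classes. In its normalized coordinates, columns and targets have polynomially many bits in $\beta$, because $[\Lambda:\mathbb Z^d]\le\Delta$. Perturbed costs are not inherited. Hence bit lengths do not accumulate along the recursion.

Items are never listed individually. Within a class we always take or delete the first remaining item. The sets $E_\tau$, $G$ and $V$ then meet each class in an interval. We bound the work for one candidate at one height.

*Linear programs.* Consider the zonotope

$$\{(Ay,\ \hat c\cdot y,\ \varphi(y)):\ y\in[0,1]^E\},$$

omitting $\varphi$ until it is defined. It has dimension $O(m)$, and its vertices have $\beta^{O(1)}$ bits. A linear function can be optimized over it by binary search and prefix sums in each class. This takes time $\tilde O(|K|_\Lambda)$.

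The polytopes $M_\tau$, $C$, $\varphi(U_\tau)$ and $W$ arise from two copies of this zonotope by adding $O(m)$ linear constraints and taking a linear image. Optimization and separation are polynomial-time equivalent for rational polyhedra with bounded encoding length of vertices or facets [GLS, Theorem 6.4.9]. So each optimization or membership test takes $\beta^{O(1)}$ zonotope optimizations.

The same applies to finding $\lambda$, and to finding $\ell$ by minimizing $\max_{\varphi(U_\tau)}(h-\ell\circ\pi)$. Both are linear programs in $d+1$ variables with separation oracles of this kind. Fatness is tested at the $2^d$ vertices of $Q^6K$.

*Lemma 7.* A maximal dissociated set is found by scanning the classes while maintaining its set of signed sums. These sums lie in $mK\cap\Lambda$, and recording their representations gives $\varphi$. Bases and lattices are computed incrementally by Gaussian elimination and Hermite normal form. The total time is $O^*(|mK|_\Lambda)$.

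*The flatness test.* By (T5), lattice reduction takes time $\tilde O(2^{|B|})$. Since $B$ is dissociated, $2^{|B|}\le|mK|_\Lambda$.

By (4), $mK\subseteq\theta'P$. The work at all heights for one candidate is therefore $O^*(|\theta'P|_\Lambda)$. By (T1) and (T2), the same bound covers enumerating its cell, listing the child's targets, and normalizing the child.

By (8), an instance is processed in time $O^*(\text{size})$. Summing over all instances gives $\tilde O(n)+O^*(\Delta)$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
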